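# Sonic shocks and composite waves for the Euler equations in several space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct shock–fan composite waves for the full unsteady Euler equations in any dimension, with no symmetry, smallness or compatibility assumptions. They include the composite waves of nonconvex gases and Chapman–Jouguet detonations with their Taylor waves. An explicit scalar $\kappa$, computed from the data, decides the type of the front. Where $\kappa>0$, the front stays exactly sonic and is followed by a square-root layer. Where $\kappa<0$, it immediately becomes a Lax shock that absorbs the fan. The criterion is sharp. Fan–shock–fan waves are also treated.

## 1. Introduction

### Previous work

For a nonconvex equation of state, the one-dimensional Riemann problem is solved by composite waves, in which a fan is attached to a sonic shock [W, Li]. A Chapman–Jouguet detonation followed by its Taylor wave [T] has the same structure.

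In several dimensions, local existence is known for shocks (Majda [Ma]), rarefaction waves (Alinhac [A], Luo–Yu [LY]) and strong detonations [CJLW]. It is also known for configurations of separated elementary waves (Chen–Li [CL], Jia–Luo [JL]). The shocks in these works are noncharacteristic, so composite waves are excluded.

The best results I know for curved composite waves have two independent variables. Lai [L1, L2] treated steady plane flows, and Lai and Sheng [LS] treated self-similar potential flows. They emphasize two difficulties: the type of the shock is not known in advance, and the flow behind a sonic shock is not $C^1$. Their tools, the hodograph transformation and characteristic decompositions, need two variables. Square-root expansions behind Chapman–Jouguet fronts, and sign conditions for them, are classical in detonation theory (see [T, K]). I claim no novelty for those expansions.

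This paper resolves both difficulties for smooth data in any dimension, with vorticity and entropy. To my knowledge it gives the first existence theorem for composite waves in that setting.

### Setting

Let $n\ge2$ and $U=(p,u,S)$, with density $\rho=1/\tau$ and sound speed $c$. The internal energy $e(\tau,S)$ is smooth, has positive definite Hessian, and satisfies $e_S>0$. It may differ on the two sides of the front, which allows detonations. Write the Euler equations as
$$A^0(\partial_t+u\cdot\nabla)U+J(\nabla)U=0,\qquad A^0=\operatorname{diag}\Big(\frac1{\rho c^2},\rho I,1\Big),\quad J(\eta)U=(\eta\cdot u,\,p\eta,\,0).\tag{1}$$
Let $\mathcal G=1+\rho c\,c_p$ be the fundamental derivative and $\Gamma=-\tau e_{\tau S}/e_S$ the Grüneisen coefficient. In a unit direction $\nu$, the fastest characteristic speed and its eigenvector are
$$\lambda=u\cdot\nu+c,\qquad r=(\rho c,\nu,0),\qquad d\lambda\cdot r=\mathcal G .$$
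Put $R=r/\mathcal G$.

A front has normal $\nu$ pointing into the upstream gas $U_-$, normal speed $\sigma$, and mass flux $\mathsf m=\rho_-(\sigma-u_-\cdot\nu)>0$. The jump conditions are
$$u-u_-=\mathsf m(\tau_--\tau)\nu,\qquad p-p_-=\mathsf m^2(\tau_--\tau),\qquad e-e_-=\tfrac12(p+p_-)(\tau_--\tau).\tag{2}$$
Put $\theta=\tau_-/\tau$. The front is *admissible* if $\lambda(U_-)\le\sigma\le\lambda(U)$. It is *sonic* if $\sigma=\lambda(U)$ and *overdriven* if $\sigma<\lambda(U)$. These are called post-sonic and transonic in [LS].

We study the piston problem. Let $M\subset\mathbb R^n$ be a smooth closed hypersurface, with gas on the side to which its normal $\nu$ points. The initial state $U^{\rm in}$ is smooth. At $t=0$ the surface starts an arbitrary smooth motion, possibly rest, and the gas slips along it. We assume the following.

* **(H1)** For each $y\in M$, the planar problem with data frozen at $y$ is solved by a shock–fan wave depending smoothly on $y$. It consists of a shock from $U_-$ to a state $U_*$ with $\theta\ne1$ and $\lambda(U_-)<\sigma=\lambda(U_*)$, then a fan of positive width, then a constant state. In the closed fan, $\mathcal G\neq0$ and there is no vacuum.
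* **(H2)** $(1+\Gamma)(\theta-1)<1$ at $U_*$.

Condition (H2) is Majda's stability condition at Mach number one. It holds for every expansion shock with $\Gamma\ge-1$. It also holds for polytropic detonations, where its left side equals $1-p_-/p$. It is equivalent to
$$k:=\frac{\theta}{2-\Gamma(\theta-1)}\in(0,1).$$

Extend $U^{\rm in}$ across $M$ and let $U_-$ be the resulting local smooth flow. Ahead of an admissible front, $U_-$ does not depend on the extension. By Lemma 1 below, a sonic front has a speed $\sigma_J(U_-,\nu)$ and a downstream state $U_J(U_-,\nu)$ determined by the upstream state. Let $\Sigma_J$ be the smooth solution of the Hamilton–Jacobi equation $\sigma=\sigma_J(U_-,\nu)$ starting from $M$.

A *characteristic pair* $(\Sigma,\bar U)$ is a smooth moving surface with a smooth function $\bar U$ on it such that $\lambda(\bar U)=\sigma$. Define
$$\kappa[\Sigma,\bar U]=\frac{\mathcal G}2\Big(\frac{\dot p}{\rho c}+\nu\cdot\dot u+c\operatorname{div}_{\Sigma}u\Big),\tag{3}$$
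where the dot is the derivative $\partial_t+(u+c\nu)\cdot\nabla$, which is tangent to $\Sigma$. Write $\kappa=\kappa[\Sigma_J,U_J]$. At $t=0$ it is determined by the curvature of $M$ and by $U^{\rm in}$ and $\nabla U^{\rm in}$ on $M$.

### Results

Let $d$ be the distance behind the front and $y\in M$ a label on it. A function is *fan-smooth* if it is smooth in $(t,d/t,y)$ up to $t=0$. This notion does not depend on the smooth moving surface through $M$ from which $d$ is measured. All solutions are considered near $M$ for a short time, and tend to the given planar waves as $t\to0$.

**Theorem 1.** Assume (H1) and (H2).

**(a)** If $\kappa>0$ on $M$, there is a unique solution with the following structure.

* The front is sonic, and so equals $\Sigma_J$.
* Between the front and a characteristic surface $\mathcal C_1$, the solution is smooth in $(t,\sqrt d,y)$. In these variables $\mathcal C_1$ is a smooth graph.
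* Between $\mathcal C_1$ and a characteristic surface $\mathcal C_2$, it is fan-smooth.
* Between $\mathcal C_2$ and the piston, it is smooth. It is continuous across $\mathcal C_1$ and $\mathcal C_2$.

In the layer, $\lambda-\sigma=-\sqrt{2\kappa d}+O(d)$. The layer has thickness $\kappa t^2/2+O(t^3)$. No admissible solution is fan-smooth up to a smooth front.

**(b)** If $\kappa<0$ on $M$, there is a unique solution with a smooth front that is fan-smooth from the front to a characteristic surface $\mathcal C_2$, continuous across $\mathcal C_2$, and smooth from there to the piston. It is overdriven for $t>0$. On the front,
$$\lambda-\sigma=\frac{|\kappa|}2\,t+O(t^2),\qquad \sigma-\sigma_J=\frac{k\,\kappa^2}{4\mathcal Gc(\theta-1)}\,t^2+O(t^3).$$

**(c)** Without any sign assumption, a solution as in (a) exists near every compact subset of $\{\kappa>0\}$, and one as in (b) near every compact subset of $\{\kappa<0\}$. For an open dense set of data, $\{\kappa=0\}$ is empty or a smooth hypersurface of $M$.

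The sign condition and the square-root singularity are forced, even among weak solutions.

**Theorem 2.** Let $(\Sigma,\bar U)$ be a characteristic pair with $\mathcal G\ne0$. Let $U$ be any weak entropy solution behind $\Sigma$ that tends uniformly to $\bar U$ as $d\to0$. Then for every test function $\varphi\geq0$ on $\Sigma\cap\{t>0\}$,
$$\operatorname*{ess\,lim}_{\epsilon\to0}\ \frac1\epsilon\int_{d=\epsilon}(\lambda-\sigma)^2\varphi=2\int_\Sigma\kappa[\Sigma,\bar U]\,\varphi .$$
In particular, no such solution has a sonic front where $\kappa<0$.

**Theorem 3.** Replace the planar wave in (H1) by a fan–shock–fan wave. Its shock is sonic on both sides, and both fans are as in (H1). Assume (H2). Then the first fan exists as a fan-smooth flow $U_-$, and $\Sigma_J$ exists in it as a smooth surface. If
$$\kappa_-:=\partial_t\big(\sigma-\lambda(U_-)\big)\big|_{\Sigma_J,\,t=0}>0\quad\text{on }M,$$
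then (a) and (b) of Theorem 1 hold.

**Corollary.** Let the gas be initially uniform and at rest, and put $H=\operatorname{div}_M\nu$.

1. Under (H1) and (H2), $\kappa=\frac12\mathcal Gc^2(\theta-1)H$. Thus a polytropic detonation ignited on any strictly mean-convex body $(H>0)$ moves at exactly the Chapman–Jouguet speed for a short time. One ignited on the wall of a strictly mean-convex vessel $(H<0)$ is overdriven at once. For expansive shock–fan waves the two cases are exchanged.
2. For an expansive fan–shock–fan wave as in Theorem 3 with $H<0$, both $\kappa_-$ and $\kappa$ are positive. The double-sonic shock therefore becomes post-sonic.

The second statement is a multidimensional counterpart of the transition in [LS, §6].

The results are local in time, and uniqueness is within the stated classes. Points with $\kappa=0$ are not treated, nor are fronts that emit characteristics upstream.

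As in [A], we first build formal solutions and then correct a *flat* error, meaning one that vanishes to infinite order. The main difficulty is (b), where the free boundary degenerates to a characteristic at the tip of the fan. Section 5 blows up this corner so that the problem becomes uniformly noncharacteristic and uniformly stable.

## 2. Preliminaries

Parametrize a moving surface $\Sigma$ by $\mathbf x(t,y)$ and write $x=\mathbf x(t,y)-d\,\nu(t,y)$. Then (1) becomes
$$\mathcal TU+B\,\partial_dU=0,\qquad \mathcal T=A^0\partial_t+\sum_i C^i\partial_{y_i},\tag{4}$$
where
$$B=(\sigma-u\cdot\nu)A^0-J(\nu),\qquad C^i=\big((\partial_t+u\cdot\nabla)y_i\big)A^0+J(\nabla y_i).$$

For a characteristic pair, $B\ge0$ with kernel $\mathbb RR$. Put $\langle V\rangle=R^*V/(R^*A^0R)$, where $*$ denotes transposition. Then
$$\langle BV\rangle=0,\qquad \langle dB[V]R\rangle=-d\lambda\cdot V,\qquad \langle\mathcal T\bar U\rangle=\kappa[\Sigma,\bar U].\tag{5}$$
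The second identity follows by differentiating $BR=(\sigma-\lambda)A^0R$. For the third, note that $r^*A^0r=2\rho$ and that $r^*$ times (1) is $\rho$ times the bracket in (3). In particular, the trace of a smooth solution on a characteristic surface has $\kappa[\Sigma,\bar U]=0$.

**Lemma 1.** Near the planar shocks, (2) is equivalent to
$$\sigma=u_-\cdot\nu+\mathsf N,\qquad u=u_-+\mathsf V\nu,\qquad S=\mathsf S,\tag{6}$$
with smooth functions $\mathsf N,\mathsf V,\mathsf S$ of $(p,p_-,S_-)$. Put $z=\lambda-\sigma$. The equation $z=0$ determines $p$ smoothly from $(p_-,S_-)$, and at $z=0$,
$$z_p=\frac{\mathcal G}{\rho c},\qquad \mathsf V=c(\theta-1),\qquad \mathsf V_p=\frac1{\rho c},\qquad \mathsf S_p=0 .$$
Moreover $\mathsf N_p=2kz/(\rho c\mathsf V)+O(z^2)$.

*Proof.* Put $\mathsf M=\mathsf m\tau/c=1-z/c$. Differentiating the last two equations of (2) with $U_-$ fixed gives
$$e_S\,dS=(\tau_--\tau)^2\,\mathsf m\,d\mathsf m,\qquad (1-\mathsf M^2)\,dp=(\tau_--\tau)\big(2-\mathsf M^2\Gamma(\theta-1)\big)\,\mathsf m\,d\mathsf m .$$
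By (H2) and the implicit function theorem, $\mathsf m$ and $S$ are smooth functions of $(p,p_-,S_-)$. Their $p$-derivatives vanish at $z=0$. Now use $\mathsf N=\mathsf m\tau_-$, $\mathsf V=(p-p_-)/\mathsf m$ and $z=c-\mathsf m\tau$. ∎

**Lemma 2.** On $[0,t_0]\times M$ or $[0,t_0]\times\mathbb R\times M$, consider
$$\mathsf A^0\,t\partial_tW+\sum_i\mathsf A^i\partial_iW=\mathsf EW+f .$$
Assume the coefficients are smooth functions of all variables and of small $W$, with bounded derivatives. Assume $\mathsf A^0,\mathsf A^i$ are symmetric and $\mathsf A^0$ is uniformly positive. Let $f$ be smooth, compactly supported and flat at $t=0$. Then a flat solution exists after shrinking $t_0$. No shrinking is needed for a linear system.

Moreover, a flat solution vanishes in any region where $f=0$, provided that at each lateral boundary point either $W=0$ or the outward boundary matrix is nonnegative.

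*Proof.* Cut $f$ off for $t\le\epsilon$ and solve with zero data. In the time variable $\log t$ this is an ordinary symmetric hyperbolic system. While $\|W\|_{C^1}$ is small, the usual energy estimate gives
$$\|W(t)\|_{H^m}\le C_m\int_0^t (t/t')^{C_m}\|f(t')\|_{H^m}\,\frac{dt'}{t'} .$$
The right side is $O(t^\infty)$, uniformly in $\epsilon$. One large $m$ therefore gives a uniform lifespan, and we let $\epsilon\to0$. The last claim is the same estimate with $m=0$ on the region. ∎

The difference of two solutions satisfies a linear system whose principal coefficients can be evaluated at either solution. We use this whenever we apply the last claim.

## 3. Fans and the piston

With $\xi=d/t$, equation (4) becomes
$$\mathcal P(U):=t\,\mathcal TU+\hat B\,\partial_\xi U=0,\qquad \hat B=B-\xi A^0,\tag{7}$$
where $\partial_t$ is now taken at fixed $\xi$. A *formal fan* is a series solution $\sum t^jU_j(\xi,y)$ whose leading term is a planar fan:
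$$\lambda(U_0)=\sigma|_{t=0}-\xi,\qquad \partial_\xi U_0=-R .$$
We continue $U_0$ slightly beyond both edges of the fan.

**Lemma 3.** (i) Given $U_0,\dots,U_{j-1}$, there is a unique $U_j$ with $U_j(0,y)$ prescribed modulo $R$.

(ii) Let $(\Sigma,\bar U)$ be a characteristic pair. If a formal fan has trace $\bar U+t^j\alpha R+O(t^{j+1})$ at $\xi=0$, with $j\ge1$, then
$$t\,\kappa[\Sigma,\bar U]+(j+1)\alpha t^j=O(t^{j+1}).$$

*Proof.* (i) The equation of order $j$ is
$$\hat B\,\partial_\xi U_j+jA^0U_j-d\hat B[U_j]R=F_j,$$
with $F_j$ known. Write $U_j=aR+V$ with $R^*A^0V=0$. The first two identities of (5) hold for $\hat B$, and give $(j+1)a+d\lambda\cdot V=\langle F_j\rangle$. This determines $a$ from $V$. The remaining equations do not contain $\partial_\xi a$, and $\hat B$ is positive definite on the complement of $R$. So they form a regular linear ODE for $V$.

(ii) Apply $\langle\cdot\rangle$, formed with $\bar U$, to (7) at $\xi=0$. Up to $O(t^{j+1})$, the first term gives $t\kappa[\Sigma,\bar U]+j\alpha t^j$ and the second gives $\alpha t^j$. ∎

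The next lemma adapts Rendall's treatment of characteristic data [R].

**Lemma 4.** Let $(\mathcal C,\bar U)$ be a characteristic pair with $\kappa[\mathcal C,\bar U]=0$. Let $U^a$ be fan-smooth, equal to $\bar U$ at $\xi=0$, with $\mathcal P(U^a)$ flat at $t=0$. Then $\mathcal P(U^a)$ can also be made flat at $\xi=0$. The correction is flat at $t=0$, vanishes at $\xi=0$, and is supported near $\xi=0$.

*Proof.* Let $E_j(t,y)$ be the Taylor coefficients of $\mathcal P(U^a)$ in $\xi$. Suppose $E_0=\dots=E_{j-1}=0$ and $\langle E_j\rangle=0$. For $j=0$ this holds by (5).

Add $\xi^{j+1}(V+\alpha R)$ to $U^a$, where $V$ is flat and solves $(j+1)BV=-E_j$. This removes $E_j$. The condition $\langle E_{j+1}\rangle=0$ takes the form
$$t\partial_t\alpha+t\sum_i\langle C^iR\rangle\partial_{y_i}\alpha=\mathsf E(t,y,\alpha)\,\alpha+f,$$
with $f$ flat. Lemma 2 solves it. For $j\ge1$ the equation is linear, so the time interval does not depend on $j$. Borel's lemma sums the corrections. ∎

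**Proposition 5.** Let $(\mathcal C,\bar U)$ be a characteristic pair starting from $M$, with $\kappa[\mathcal C,\bar U]=0$.

(i) Given a planar fan $U_0$ starting from $\bar U|_{t=0}$, there is a unique fan-smooth solution behind $\mathcal C$ with leading term $U_0$ and trace $\bar U$. For each smooth $\xi_1(y)$ in its range, it contains a unique smooth characteristic surface $d=\xi_1t+O(t^2)$.

(ii) If the normal velocity of $\bar U$ equals that of the piston at $t=0$, there is a unique smooth solution between $\mathcal C$ and the piston with trace $\bar U$.

*Proof.* (i) By Lemma 3 there is exactly one formal fan with trace $\bar U$. Sum it by Borel's lemma, add a flat function to make the trace exact, and apply Lemma 4. The error $E=\mathcal P(U^a)$ is now flat at $t=0$ and at $\xi=0$. Hence $E\,1_{\xi>0}$ is smooth.

Extend the coefficients to $\xi\in\mathbb R$ and cut off the source beyond the fan. Lemma 2 gives a flat $W$ with
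$$\mathcal P(U^a+W)-\mathcal P(U^a)=-E\,1_{\xi>0}.$$
Since $B\ge0$ on $\mathcal C$, we have $W=0$ for $\xi\le0$. So $U^a+W$ is the required solution.

A surface $d=t\psi(t,y)$ is characteristic when $\partial_t(t\psi)=\mathcal H(t,y,\psi,t\nabla\psi)$, where $\mathcal H$ is smooth and $\mathcal H(0,y,\xi,0)=\xi$. Thus $\psi_t=(\mathcal H-\psi)/t$ is a regular Hamilton–Jacobi equation, which we solve with $\psi(0)=\xi_1$.

Any other solution has the same formal series, so the difference is flat. It vanishes by Lemma 2, applied between $\mathcal C$ and the rear characteristic of that solution.

(ii) Seek a Taylor series in $(t,d)$. Its part of degree $j$ solves $A^0\partial_tU_j+B\partial_dU_j=F_j$, with coefficients frozen at $t=d=0$. Polynomial solutions exist. They differ by $\sum\alpha_i(d-b_it)^jr_i$, where $Br_i=b_iA^0r_i$ and only $r_i=R$ has $b_i=0$.

The trace modulo $R$ fixes the coefficients with $b_i\ne0$. The slip condition on $d=ct+O(t^2)$ fixes the last one, because $R$ has nonzero normal velocity. The $R$-component of the trace is then correct by the proof of Lemma 3(ii), with $j$ in place of $j+1$.

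Sum the series, correct the trace and the slip condition by flat terms, and apply Lemma 4. This gives $U^a$, smooth in $(t,x)$, whose error $E$ in (1) is flat on $\mathcal C$.

Now use the standard theorem that the Euler equations, with a smooth source and the slip condition on a smooth wall, have a local smooth solution for smooth data compatible to all orders [G, S]. Take the source $E\,1_{d<0}$ and the data $U^a|_{t=0}$. These are compatible because $E\,1_{d>0}$ is flat at $t=0$ in the gas region. By the energy inequality the solution equals $U^a$ for $d\le0$. The energy inequality between $\mathcal C$ and the piston gives uniqueness. ∎

## 4. The sonic case

### Proof of Theorem 1(a)

Use coordinates attached to $\Sigma_J$, and put $s=\sqrt d$. Then (4) reads
$$B\,\partial_sU+2s\,\mathcal TU=0.\tag{8}$$

*Formal solution.* Insert $U=U_J+\sum_{j\ge1}s^jU_j(t,y)$. Write $U_j=a_jR+V_j$ with $R^*A^0V_j=0$, and put $B_J=B(U_J)$. Order zero gives $V_1=0$. Order one is
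$$2B_JU_2+dB[U_1]U_1+2\mathcal TU_J=0 .$$
By (5), it can be solved for $V_2$ exactly when $a_1^2=2\kappa$. Choose $a_1=-\sqrt{2\kappa}$. For $j\ge2$, order $j$ is
$$(j+1)B_JU_{j+1}+j\,dB[U_1]U_j+dB[U_j]U_1=F_j,$$
where $F_j$ depends only on $U_1,\dots,U_{j-1}$. In its solvability condition $a_j$ has coefficient $-(j+1)a_1\neq0$. So this equation determines $a_j$ and $V_{j+1}$. Borel's lemma gives $U^a$ solving (8) up to an error flat at $s=0$.

*Exact solution.* Let $P(t,y)$ be the $A^0$-orthogonal projection onto $R$. Set
$$\Lambda=P+\sqrt s\,(I-P),\qquad U=U^a+s^2\Lambda W .$$
Multiply (8) by $s^{-2}\Lambda^*$. The result is a symmetric system for $W$ with a flat source and coefficients smooth in $(\sqrt s,t,y,W)$. Indeed $\Lambda^*B_J\Lambda=sB_J$, and $s\Lambda^{-1}\partial_s\Lambda$ is smooth. The coefficient of $s\partial_sW$ is $s^{-1}\Lambda^*B\Lambda$. By (5), its value at $s=0$ is
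$$B_J+\sqrt{2\kappa}\,P^*A^0P>0 .$$
Extend the coefficients and source to $t\in\mathbb R$. Lemma 2 now applies, with $\sqrt s$ as time and $(t,y)$ as space variables. It gives an exact solution for $0\le s\le s_0$ and $0\le t\le t_0$.

*The remaining regions.* A surface $s=s_1(t,y)$ is characteristic when
$$\partial_t(s_1^2)=\mathcal H\big(t,y,s_1,\nabla (s_1^2)\big),\qquad \mathcal H(t,y,s,0)=\sigma-\lambda=-a_1s+O(s^2),$$
with $\mathcal H$ smooth. Dividing by $2s_1$ gives a regular Hamilton–Jacobi equation. Its solution with $s_1(0)=0$ is
$$s_1=-a_1t/2+O(t^2)=t\sqrt{\kappa/2}+O(t^2).$$
This is $\mathcal C_1$. With its trace it forms a smooth characteristic pair, and (3) vanishes on it because $U$ is smooth near $\mathcal C_1$ for $t>0$. Proposition 5(i) attaches the fan and provides its rear characteristic $\mathcal C_2$. Proposition 5(ii) fills the region up to the piston.

*Uniqueness.* Another solution with this structure has the same front and trace. Since its layer lies in $s>0$, it has $a_1<0$, and hence the same series in $s$. The difference is therefore flat at $s=0$. Apply the last claim of Lemma 2 in its layer. The outward boundary matrices on $t=t_0$ and on its surface $\mathcal C_1$ are nonnegative, so the difference vanishes. Proposition 5 gives uniqueness in the other regions.

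The last assertion of (a) follows from (9) below. ∎

### Proof of Theorem 2

Write the conservation laws as $\partial_t\mathbf u+\operatorname{div}\mathbf f=0$. Let $\mathbf F=\sigma\mathbf u-\mathbf f\cdot\nu$ be the flux through $d=\text{const}$. Let $\mathbf Q$ be the corresponding flux of the strictly convex entropy $\mathbf e=-\rho S$.

Extend $\bar U$ independently of $d$, and let $\mathbf r$ be its residual in the conservation laws at $d=0$. Its entropy residual is $\mathbf e'(\bar U)\mathbf r$. Subtract the equations for $U$ and $\bar U$, and integrate over $0<d<\epsilon$ against a smooth vector $\phi(t,y)$. The tangential flux terms are $o(\epsilon)$, because $U\to\bar U$. Hence, for almost every $\epsilon$,
$$\int_{d=\epsilon}\phi\cdot\big(\mathbf F(U)-\mathbf F(\bar U)\big)=-\epsilon\int_\Sigma\phi\cdot\mathbf r+o(\epsilon).$$
The analogous inequality holds for $\mathbf Q$. Combining the two gives
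$$\int_{d=\epsilon}\varphi\,\Big(\mathbf Q(U)-\mathbf Q(\bar U)-\mathbf e'(\bar U)\big(\mathbf F(U)-\mathbf F(\bar U)\big)\Big)\le o(\epsilon).$$

The bracket vanishes to second order at $\bar U$. Its Hessian $\mathbf e''\mathbf F'$ is nonnegative with kernel $\mathbb RR$, since $\sigma$ is the largest characteristic speed. Write $U-\bar U=aR+V$ with $d\lambda\cdot V=0$, and put $I=\int_{d=\epsilon}\varphi a^2$. We obtain
$$\int_{d=\epsilon}\varphi|V|^2\le o(I)+o(\epsilon).$$

Now take $\phi=\varphi l$, where $l$ is the left eigenvector dual to $R$. Then $l\cdot\mathbf r=\kappa[\Sigma,\bar U]$, and
$$l\cdot\big(\mathbf F(U)-\mathbf F(\bar U)\big)=-\tfrac12a^2+O\big(|a||V|+|V|^2+|a|^3\big).$$
Therefore $I=2\epsilon\int\varphi\,\kappa[\Sigma,\bar U]+o(I)+o(\epsilon)$. Since $\lambda-\sigma=a+O(|U-\bar U|^2)$, the theorem follows. ∎

## 5. The overdriven case

### Step 1. The formal solution

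In coordinates attached to $\Sigma_J$, seek a formal fan and a front $d=\psi=\sum_{j\ge2}t^j\psi_j(y)$. The first equation of (6) has the form
$$\psi_t=\mathcal H(t,y,\psi/t,\nabla\psi,p),\qquad \mathcal H(t,y,0,0,p_J)=0 .$$
At $t=0$ the derivative of $\mathcal H$ in $p$ vanishes, by Lemma 1. So does its derivative in $\psi/t$, because $U_-$ is smooth.

Thus order $j$ of this equation determines $\psi_{j+1}$ from $\psi_2,\dots,\psi_j$ and $U_0,\dots,U_{j-1}$. In particular $\psi_2=0$. The other equations of (6) then prescribe $U_j(0,y)$ modulo $R$, since $\partial_p(p,\mathsf V\nu,\mathsf S)$ is parallel to $R$. By Lemma 3(i), there is exactly one formal solution.

Its front is $\xi=O(t^2)$, and its trace is $U_J+t\alpha R+O(t^2)$. Lemma 3(ii) gives $\alpha=-\kappa/2$, so on the front
$$\lambda-\sigma=-\tfrac12\kappa t+O(t^2).\tag{9}$$
For $\kappa>0$ this violates admissibility, which completes (a). From now on $\kappa<0$. The expansions in (b) follow from (9) and Lemma 1.

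Sum the series to obtain a front $\Sigma^a$ and a fan-smooth $U^a$, defined slightly beyond $\Sigma^a$. They satisfy (1) and (6) up to errors flat at $t=0$. Attach the coordinates $(t,d,y)$ to $\Sigma^a$. Choose the parametrization so that $\partial_t\mathbf x$ and $u_-$ have the same tangential part. Then
$$(\partial_t+u_-\cdot\nabla)y_i=0\quad\text{on }\Sigma^a.\tag{10}$$

### Step 2. Blowing up the corner

Put $K=\max_M|\kappa|$ and $\beta(y)=|\kappa|/(2K)\in(0,\frac12]$. Define
$$h=d+Kt^2,\qquad \delta=\sqrt{h/t},\qquad q=Kt^2/h,\qquad T=\log h,\qquad X=-\log q,\qquad \ell=t\delta .$$
Then
$$t=q\delta^2/K,\qquad \xi=(1-q)\delta^2,\qquad h=q\delta^4/K .$$
So a fan-smooth function equals its value at $t=\xi=0$ plus $\delta^2$ times a smooth function of $(\delta,q,y)$. The region behind $\Sigma^a$ is $X>0$, and $t\to0$ corresponds to $T\to-\infty$. The derivatives in (4) become
$$\partial_0:=t\partial_t=2q\,\partial_T+(2q-2)\partial_X,\qquad \partial_1:=h\partial_d=\partial_T+\partial_X .$$

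Let $P(y)$ be the $A^0(U_*)$-orthogonal projection onto $r$. Set
$$\Lambda=P+\delta(I-P),\qquad U=U^a+h\Lambda W .$$
Multiply (4) by $(t/h)\Lambda^*$. The principal part becomes
$$\Lambda^*A^0\Lambda\,\partial_0+\delta^{-2}\Lambda^*B\Lambda\,\partial_1+\sum_i\delta^{-1}\Lambda^*C^i\Lambda\,\ell\partial_{y_i}.$$

At $t=\xi=0$ we have $Br=0$. By (10) we also have $r^*C^ir=r^*J(\nabla y_i)r=0$ there. Hence these symmetric coefficients are smooth in $(\delta,q,y,W)$, including at $\delta=0$. The terms of order zero are smooth as well. They involve only these coefficients, logarithmic derivatives of $h\Lambda$, and $t$ times first derivatives of $U^a$.

To compute the limit, write $W=wr+w'r'+(0,v,S)$, with $r'=(\rho c,-\nu,0)$ and $v\perp\nu$. By (9),
$$\sigma-\lambda(U^a)=\xi-\tfrac12|\kappa|t+O(\delta^4)=b\,\delta^2+O(\delta^4),\qquad b=1-q-q\beta .$$
Let $(\varsigma,\mu,\eta)$ be dual to $(\partial_0,\partial_1,\ell\nabla_M)$. At $\delta=0$ the symbol is the quadratic form
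$$2\rho(\varsigma+b\mu)\,w^2+2\rho c\,w\,\eta\cdot v+\mu\big(4\rho c\,w'^2+\rho c|v|^2+cS^2\big).\tag{11}$$
This is a transonic small-disturbance system.

The covectors $dT$ and $dX$ both have $\mu=1$ and $\eta=0$. For them, $\varsigma+b\mu$ equals $1+q-q\beta\ge1$ and $q-1-q\beta\le-\beta$ respectively. So for small $\delta$, uniformly in $q\in[0,1]$:

* the coefficient $\mathsf A^T$ of $\partial_T$ is positive definite;
* the coefficient $\mathsf A^X$ of $\partial_X$ is invertible, with exactly one negative eigenvalue.

### Step 3. The boundary conditions

Seek the true front as $X=h\Phi(T,y)$. If it is $d=\psi(t,y)$, then
$$\psi/t\approx h\delta^2\Phi,\qquad \psi_t\approx h\delta^2(\partial_0\Phi+4\Phi),\qquad \nabla\psi\approx h\delta\,\ell\nabla_M\Phi .$$
The errors carry an extra factor $\delta^2$ and are smooth in the rescaled variables.

Subtract (6) on $\Sigma^a$ from (6) on the true front. The normal changes by $\nabla\psi$ to first order. By (10), the quantity $\sigma-u_-\cdot\nu$ changes by $-\psi_t$, up to quadratic terms and a smooth multiple of $\psi/t$. On $\Sigma^a$, Lemma 1 and (9) give
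$$\mathsf N_p=\frac{2k\beta\delta^2}{\rho c\mathsf V}+O(\delta^4),\qquad \mathsf V_p=\frac1{\rho c}+O(\delta^2),\qquad \mathsf S_p=O(\delta^2).$$
Divide the first equation by $h\delta^2$ and the others by $h\delta$. Quadratic terms are $O(h^2)$, and $h=O(\delta^4)$, so they remain small. The limiting boundary operator is
$$\mathcal B(W,\Phi)=\big(\mathsf V\partial_0\Phi+2k\beta w+a(y)\Phi,\ \ v-\mathsf V\ell\nabla_M\Phi,\ \ w',\ \ S\big),\tag{12}$$
with $a$ smooth and $\mathsf V=c(\theta-1)\ne0$.

Straighten the front by substituting $X+h\chi(X)\Phi$ for $X$, where $\chi$ is a cutoff equal to $1$ near $0$. Let $Z'$ denote the fields $\partial_T$ and $\ell Y$, with $Y$ in a finite family spanning $TM$, and let $Z=(Z',\partial_X)$. Put $\mathbf W=(W,\chi_1\Phi,\chi_1Z'\Phi)$, with a cutoff $\chi_1$ equal to $1$ on the support of $\chi$. The problem is now
$$L(\mathbf W)W=F(\mathbf W)+f\quad (X>0),\qquad \mathcal B(W,\Phi)=\delta\,G(\mathbf W)+g\quad(X=0).\tag{13}$$
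It has the following properties.

* $L$ is a symmetric first-order operator in the fields $Z$.
* Its coefficients, $F$ and $G$ are smooth in $(\delta,q,y,\mathbf W)$, and $F(0)=G(0)=0$.
* At $\delta=0$ its symbol is (11). For $\delta\neq0$ it is congruent to an Euler symbol, after a linear change of covector.
* All $Z$-derivatives of $f$ and $g$ are $O(h^\infty)$, because $h\ge Kt^2$.

### Step 4. Uniform stability

Let $\|\cdot\|_{m,\gamma}$ be the sum of the norms $\gamma^{m-|\alpha|}\|e^{-\gamma T}Z^\alpha\,\cdot\,\|_{L^2}$ over $|\alpha|\le m$. Let $|\cdot|_{m,\gamma}$ be its boundary analogue. We use the following form of the Kreiss–Majda theory.

> Consider a noncharacteristic symmetric hyperbolic system on a half-space, with a boundary operator of order zero in $W$ and order one in $\Phi$. Let the coefficients depend smoothly on parameters in a compact set. Assume:
>
> (i) each real characteristic root either has locally constant multiplicity, in frequency and parameters, or has a kernel on which $\mathsf A^X$ is definite;
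>
> (ii) for all nonzero frequencies with $\operatorname{Re}\varsigma\ge0$, the principal boundary symbol is an isomorphism on (stable subspace)$\,\times\,\mathbb C$.
>
> Under (i), condition (ii) is open in the parameters. If the parameters are Lipschitz functions, then for $\gamma\ge\gamma_0$,
> $$\gamma^{1/2}\|W\|_{0,\gamma}+|W|_{0,\gamma}+|\Phi|_{1,\gamma}\le C\big(\gamma^{-1/2}\|LW\|_{0,\gamma}+|\mathcal B(W,\Phi)|_{0,\gamma}\big).\tag{14}$$
> The constants depend only on the compact set and the Lipschitz bound. With constant multiplicities and smooth coefficients, the problem is solvable in the norms of order $m$ for large $\gamma$.

The symmetrizers are given by [MZ, Theorem 5.6]: the two kinds of roots in (i) are geometrically regular and totally nonglancing. For the front, Lipschitz coefficients and solvability, see [Ma, Me].

*Verification of (i).* For $\delta\ne0$ the multiplicities are those of the Euler equations, namely $1,n,1$. The determinant of (11) is a nonzero multiple of
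$$\mu^n\big(2\mu(\varsigma+b\mu)-c|\eta|^2\big).$$
So at $\delta=0$ the three roots remain distinct except where $\mu=0$ and $\eta=0$. There the kernel is $\{w=0\}$, on which $\mathsf A^X$ is positive definite.

*Verification of (ii).* It suffices to take $\delta=0$ and $q=1$. Modes $e^{\varsigma T/2+(\mu-\varsigma/2)X}$ with tangential frequency $\eta$ satisfy
$$2(\varsigma-\beta\mu)w+ic\,\eta\cdot v=0,\qquad \mu v+i\eta w=0,\qquad \mu w'=\mu S=0 .$$
Let $\omega=\sqrt{\varsigma^2+2\beta c|\eta|^2}$, with $\operatorname{Re}\omega>0$ when $\operatorname{Re}\varsigma>0$, extended by continuity. For $\eta\ne0$, the stable subspace is spanned by the vectors with $w=0$ and $\eta\cdot v=0$, together with
$$(w,v)=\Big(\frac{\varsigma-\omega}{2\beta},\,-i\eta\Big).$$

Suppose the principal part of (12) vanishes on a stable vector, and let $\alpha$ be its coefficient along this last vector. The last three conditions kill all other components and give $\mathsf V\Phi=-\alpha$. The first condition becomes
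$$\big((1-k)\varsigma+k\omega\big)\,\alpha=0 .$$
Recall that $0<k<1$. If $\operatorname{Re}\varsigma>0$, the factor has positive real part. If $\varsigma$ is imaginary, then $\omega$ is either positive, or a nonnegative multiple of $\varsigma\neq0$. So the factor never vanishes, and $\alpha=\Phi=0$.

For $\eta=0$ the stable subspace is $\{w=0\}$, and (12) gives $W=0$ and $\Phi=0$ directly. In both cases the domain and the target have dimension $n+2$. This proves (ii) for all small $\delta$.

### Step 5. Solving the nonlinear problem

Fix a small $\delta_0$. In $L$ and in $\ell=q\delta^3/K$, replace $\delta$ by a smooth truncation that equals $\delta$ for $\delta\le\delta_0$ and $2\delta_0$ for $\delta\ge3\delta_0$. Let $\chi_0$ be a cutoff equal to $1$ for $\delta\le\delta_0/2$ and to $0$ for $\delta\ge\delta_0$. Obtain both by rescaling fixed functions of $\delta/\delta_0$, so that all bounds below are independent of $\delta_0$.

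Give $\mathbb R\times[0,\infty)\times M$ the metric $dT^2+dX^2+\ell^{-2}g_M$, and use its volume in the norms. All derivatives of $\log\ell$ are bounded, and $\ell$ is bounded above. Hence the unit charts $(T-T_0,\ X-X_0,\ (y-y_0)/\ell(T_0,X_0))$ have uniformly smooth transition maps and a uniform partition of unity. In particular the Sobolev and Gagliardo–Nirenberg inequalities hold.

*The linear problem.* Let $\|\mathbf W\|_{\rm Lip}$ be the $W^{1,\infty}$ norm on $\{T\le0\}$, and suppose it is at most $1$. In boundary charts, (14) holds uniformly for $L(\chi_0\mathbf W)$ by Step 4. In interior charts it is the ordinary energy estimate. The commutators with the partition of unity, and the term $a\Phi$, are absorbed for large $\gamma$. So (14) holds globally.

In each chart $\delta$ has a positive lower bound, so the multiplicities are constant and the local problem is solvable for large $\gamma$. Changing $\gamma$ is a bounded perturbation of the conjugated operator. The method of continuity therefore extends solvability to every $\gamma$ for which the a priori estimates hold. Patching local solutions gives a global right inverse up to an error $O(\gamma^{-1})$, which a Neumann series removes. The same argument applies in the norms of order $m$.

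*The iteration.* Starting from zero, define $\mathbf W\mapsto\mathbf W^+$ by
$$L(\chi_0\mathbf W)W^+=F(\chi_0\mathbf W)+\chi_0f,\qquad \mathcal B(W^+,\Phi^+)=\delta\,G(\chi_0\mathbf W)+\chi_0g .$$
Put $\mathcal E=\|W\|_{m,\gamma}+|\mathbf W|_{m,\gamma}$. Apply (14) to the tangential derivatives. Recover normal derivatives from the equation, using the invertibility of $\mathsf A^X$. Estimate commutators by the weighted Gagliardo–Nirenberg inequalities, as in [Me]. If $\|\mathbf W\|_{\rm Lip}\le1$, this gives
$$\mathcal E^+\le C\delta_0\,\mathcal E+C_m\gamma^{-1/2}\big(\mathcal E^++\mathcal E+\mathcal E\,\|\mathbf W^+\|_{\rm Lip}\big)+C_m\big(\|\chi_0f\|_{m,\gamma}+|\chi_0g|_{m,\gamma}\big).\tag{15}$$
Here $C$ does not depend on $m$. Indeed the only top-order boundary term is $\delta\chi_0G'\,Z'^\alpha\mathbf W$, and the others gain a factor $\gamma^{-1}$.

Fix $m=m_0>(n+3)/2$, so that $\mathcal E$ controls the Lipschitz norm. Take $\gamma$ large and then $\delta_0$ small. The data norms tend to zero with $\delta_0$, by flatness. So (15) keeps all iterates small in this norm.

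For every other $m$ and all large $\gamma$, (15) now bounds the iterates uniformly, with the same $\delta_0$. Estimate (14) applied to differences gives contraction for $m=0$. The limit solves (13) for $\delta\le\delta_0/2$, and all its $Z$-derivatives are $O(h^\infty)$.

In this region $h\le t$, and $\partial_t,\partial_\xi,\partial_y$ are combinations of the fields $Z$ with coefficients bounded by powers of $1/t$. Hence the corrections to $U^a$ and $\Sigma^a$ are flat at $t=0$. We have obtained a smooth front and an exact fan-smooth solution for small $t$ and $\xi$.

Choose a characteristic surface inside this region. Proposition 5(i) continues the solution through the rest of the fan, smoothly because of uniqueness on the overlap. Proposition 5(ii) continues it to the piston.

### Step 6. Uniqueness

By Step 1, another solution has the same formal series. It therefore gives a flat solution of (13). The difference $\mathbf W$ of the two solves a linear problem whose right sides are $O(|\mathbf W|)$ in the interior and $O(\delta|\mathbf W|)$ on the front.

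Work ahead of a characteristic surface with small $\xi>0$, and in $T<T_1$ with $T_1$ very negative. Near that surface use the ordinary energy estimate, whose boundary term has the good sign. So (14) still holds. Cut off near $T=T_1$ and let $\gamma\to\infty$. The difference vanishes for $T<T_1-1$, and hence for small $t$. Proposition 5 gives uniqueness farther back. This proves Theorem 1(b). ∎

## 6. The remaining statements

**Proof of Theorem 1(c).** Since $u_J=u_-+\mathsf V\nu$, formula (3) reads
$$\kappa=\frac{\mathcal G}2\Big(\frac{\dot p_J}{\rho c}+\dot{\mathsf V}+\nu\cdot\dot u_-+c\operatorname{div}_\Sigma u_-+c\,\mathsf VH\Big),\tag{16}$$
where $p_J$ and $\mathsf V$ depend only on $(p_-,S_-)$. The front is noncharacteristic for $U_-$. So by (4) we can change $\dot U_-$ arbitrarily at $t=0$ by changing $\partial_\nu U^{\rm in}$, while keeping $U^{\rm in}|_M$ fixed. In this way any smooth function can be added to $\kappa|_M$ without affecting (H1) or (H2).

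Given a compact set on which $\kappa$ has one sign, modify the data away from it so that $\kappa$ has that sign on all of $M$. Then apply (a) or (b). For the last assertion, add a small constant to $\kappa$ and use Sard's theorem. ∎

**Proof of Theorem 3.** Apply Proposition 5(i) to the leading characteristic of the smooth flow. This gives the first fan $U_-$, continued slightly past the position of the shock.

When $\sigma=\lambda(U_-)$, the conservative jump conditions have zero derivative with respect to $U_-$ in the direction $r(U_-)$. By Lemma 1, these conditions and $\sigma=\lambda(U)$ determine $(U_J,\sigma_J)$ nondegenerately. Therefore

> $(\ast)$ at a double-sonic shock, $\sigma_J$ and $U_J$ are stationary under variation of $U_-$ along the first fan.

Measure $d$ from any smooth surface with the initial speed of the shock. For a front $d=\psi$, the equation $\sigma=\sigma_J$ reads $\psi_t=\mathcal H(t,y,\psi/t,\nabla\psi)$. By $(\ast)$, both $\mathcal H$ and its derivative in $\psi/t$ vanish at $(0,y,0,0)$. With $\psi=t^2\phi$ we get
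$$t\phi_t+2\phi=a(y)+t\,\tilde{\mathcal H}(t,y,\phi,\nabla\phi),$$
with $a$ and $\tilde{\mathcal H}$ smooth. This equation has a unique formal solution. The flat remainder and its gradient satisfy a system with scalar principal part, to which the proof of Lemma 2 applies. So $\Sigma_J$ exists and is unique, and $U_J$ is smooth on it.

Section 4 uses only the smoothness of $(\Sigma_J,U_J)$. In Section 5, the smoothness of $U_-$ enters twice. In Step 1 it gives the vanishing of the derivative in $\psi/t$, which now follows from $(\ast)$. In Step 3 we need only that $U_-$ changes by a smooth multiple of $\psi/t$, and this holds for fan-smooth $U_-$.

In both cases the front is within $O(t^3)$ of $\Sigma_J$. Hence $\sigma-\lambda(U_-)=\kappa_-t+O(t^2)>0$, and the front is admissible. ∎

**Proof of the Corollary.** Part 1 follows from (16), with $U_-$ constant and $\mathsf V=c(\theta-1)$.

For part 2, expansive means $\theta<1$ and $\mathcal G>0$ in both fans. Let $\zeta$ be the signed distance from $M$ along $\nu$, and put $u_\nu=u\cdot\nu$. The first fan is isentropic, and $I_\pm=u_\nu\pm\int c\,d\rho/\rho$ satisfy
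$$\big(\partial_t+(u_\nu\pm c)\partial_\zeta\big)I_\pm=\mp c\,u_\nu H+O(t).$$
Write $I_-=\text{const}+t\,g(\zeta/t,y)+O(t^2)$. Then $g-2cg'=c\,u_\nu H$, with $g=0$ at the head of the fan. Behind the head $u_\nu<0$, so $u_\nu H>0$. Integrating backward from the head gives $g>0$.

By $(\ast)$, along $\Sigma_J$ at $t=0$ we have $\dot p_J=0$ and $\dot\sigma=\nu\cdot\dot u_J=g$. Since $u_J\cdot\nu<0$,
$$\kappa=\tfrac12\mathcal G\,\big(g+c\,(u_J\cdot\nu)H\big)>0 .$$

On the upstream side, $d\lambda=\frac12\mathcal G\,dI_++(1-\frac12\mathcal G)\,dI_-$. So the upstream characteristic with the same initial speed has acceleration $g-\frac12\mathcal G_-\big(g+c_-(u_-\cdot\nu)H\big)$. Because $\lambda(U_-)=\zeta/t$ at leading order, $\kappa_-$ is half the difference between the accelerations of $\Sigma_J$ and of this characteristic:
$$\kappa_-=\tfrac14\mathcal G_-\big(g+c_-(u_-\cdot\nu)H\big)>0 .\qquad ∎$$
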